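\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\MM}{\mathcal M}
\newcommand{\XX}{\mathcal X}
\newcommand{\CC}{\mathcal C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\one}{\mathbf 1}
\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\pr}{pr}
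\DeclareMathOperator{\covol}{covol}

\title{Totally real fields with odd narrow class number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $n\geq2$. We prove that infinitely many totally real fields of degree $n$ with Galois group $S_n$ have odd narrow class number. The number of such fields with discriminant at most $X$ grows at least like a power of $X$, even if finitely many given primes are required to split completely. The proof uses theta series to count, modulo $2$, self-adjoint operators on unimodular lattices.
\end{abstract}
\maketitle

\section{Introduction}

By an $S_n$-field we mean a number field of degree $n$ whose Galois closure has group $S_n$. The narrow class number $h^+(K)$ of a number field $K$ is the order of the group of fractional ideals modulo principal ideals with a totally positive generator. When $K$ is totally real of degree $n$, the number $h^+(K)$ is odd exactly when the class number is odd and the units of $K$ realize all $2^n$ patterns of signs. By the genus theory of Gauss, this happens for $K=\Q(\sqrt r)$ whenever $r\equiv1\pmod 4$ is prime. For odd $n$, the heuristics of Dummit and Voight \cite{DV} predict that it happens for a positive proportion of totally real $S_n$-fields.

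The known approach to such questions for $n>2$ is to bound the average number of $2$-torsion classes. This was done for class groups of cubic fields by Bhargava \cite{Bhargava}, and for their narrow class groups by Bhargava and Varma \cite{BV}. Ho, Shankar and Varma \cite{HSV} treated fields of any odd degree that are defined by binary forms. For those with $r_2$ complex places, they showed that the narrow class group has on average at most $1+2^{-r_2}$ elements of order dividing $2$. When $r_2\geq1$, it follows that infinitely many of these fields have odd narrow class number. Siad \cite{Siad1,Siad2} proved bounds of the same kind for monogenic fields, of even as well as odd degree, with consequences for class numbers and for signs of units. The term $2^{-r_2}$ is present in his bounds for the narrow class group too. Thus for totally real fields none of these bounds is less than $2$, and for totally real cubic fields the true average is exactly $2$. Such an average does not rule out that the narrow class number is always even.

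In this paper we settle the totally real case, in every degree. Our main result is Theorem~\ref{T:main}, in the last section, and it says the following.

\medskip
{\em Let $n\geq2$. There is a constant $\delta=\delta(n)>0$ such that, for every finite set $S_0$ of primes and all sufficiently large $X$, there are at least $X^\delta$ totally real $S_n$-fields of discriminant at most $X$ that have odd narrow class number and in which every prime of $S_0$ splits completely.}
\medskip

As far as we know, even the infinitude of totally real $S_n$-fields with odd narrow class number does not appear in the literature for any $n\geq4$. Our exponent $\delta$ is small, and we do not obtain a positive proportion.

We now outline the argument. Let $f$ be an irreducible monic integer polynomial with real roots, and consider self-adjoint operators with characteristic polynomial $f$ on positive definite unimodular lattices. The relation between such operators and ideal classes goes back to Taussky \cite{Taussky}, and in the general form given by Wood \cite{Wood} it also underlies \cite{HSV,Siad1,Siad2}. We need only one consequence of it: if the number of these operators, up to isomorphism, is odd, then the field defined by $f$ has odd narrow class number. So we study the parity of this number instead of its average.

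We sort the operators by their reductions modulo an auxiliary odd prime $\ell$. Each polynomial $f$, irreducible or not, then gives a counting function on the space of symmetric matrices over $\F_\ell$. These functions make up the coefficients of theta series. From the $q$-expansion principle we deduce that their span in characteristic $2$ is stable under the finite Fourier transform. The use of modular forms to prove indivisibility of class numbers by an odd prime is familiar for quadratic fields, from the work of Kohnen and Ono \cite{KO} and Bruinier \cite{Bruinier}, which follows Hartung's use of class number relations \cite{Hartung}. In particular, the idea of applying the $q$-expansion principle at an auxiliary prime appears in \cite{Bruinier}, and that of using Sturm's theorem to get a count appears in \cite{KO}.

The rest is an induction on the degree. Suppose that $k$ has degree $n-1$ and odd narrow class number, and that $\ell$ is inert in $k$. The algebra $k\times\Q$ supplies counting functions that are characteristic functions of single orbits. We take a suitable linear combination of them, apply the Fourier transform, discard the matrices whose characteristic polynomial is a power of an irreducible one, and apply the Fourier transform again. In characteristic $2$ most terms cancel in pairs, and the result can be computed exactly. It is nonzero at a matrix with irreducible characteristic polynomial, and this forces the existence of a field of degree $n$ with odd narrow class number. The new field can be made to agree with $k\times\Q$ at finitely many given primes, which determines its Galois group.

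\section{Self-adjoint operators and narrow class groups}\label{S:operators}

Until Section~\ref{S:main} we fix an integer $n\geq3$. The symbols $\kappa_1,\kappa_2,\ldots$ denote constants, at least $1$, that depend only on $n$. For a number field $K$ we write $\OO_K$ for its ring of integers and $d_K$ for the absolute value of its discriminant.

\begin{definition}
A {\em unimodular lattice} is a free $\Z$-module $L$ of finite rank with a positive definite, integer valued, symmetric bilinear form $a\cdot b$ of determinant $1$. We write $\Sym(L)$ for the group of self-adjoint endomorphisms of $L$. A {\em pair} $(L,x)$ consists of a unimodular lattice $L$ of rank $n$ and an element $x\in\Sym(L)$. An isomorphism of pairs is an isometry that intertwines the two operators.
\end{definition}

\begin{definition}
Let $M$ be a positive integer. A {\em class modulo $M$} is an orbit $C$ of $\GL(n,\Z/M\Z)$ acting by conjugation on $n\times n$ matrices over $\Z/M\Z$. A pair $(L,x)$ {\em belongs to} $C$ if the matrix of $x$ on $L/ML$ lies in $C$. For a monic $f\in\Z[X]$ of degree $n$, let $\PP(f,C)$ be the set of isomorphism classes of pairs that belong to $C$ and have characteristic polynomial $f$. Let $s(f)$ be the sum of the squares of the roots of $f$.
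\end{definition}

Note that belonging to $C$ is a condition that ignores the bilinear form. If $(L,x)$ has characteristic polynomial $f$, then the roots of $f$ are real and $\tr(x^2)=s(f)$. There are finitely many unimodular lattices of rank $n$ up to isometry, and $\tr(x^2)$ is positive definite on $\Sym(L)$. Hence only finitely many pairs, up to isomorphism, have a given value of $\tr(x^2)$. In particular $\PP(f,C)$ is finite.

For an order $R$ in a totally real field, let $\Pic^+(R)$ be the group of invertible fractional $R$-ideals modulo those with a totally positive generator.

\begin{lemma}\label{L:pic}
Let $R$ be an order in a totally real field $K$. Then $h^+(K)$ divides $|\Pic^+(R)|$. Moreover, $|\Pic^+(R)|$ is odd if and only if $|\Pic(R)|$ is odd and every totally positive unit of $R$ is the square of a unit of $R$. The last condition holds if and only if the units of $R$ have all possible patterns of signs.
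\end{lemma}

\begin{proof}
Each narrow ideal class of $K$ contains an ideal prime to the conductor of $R$, and such an ideal is generated by an invertible ideal of $R$. So $\Pic^+(R)$ surjects onto $\Pic^+(\OO_K)$. Let $m=[K:\Q]$. The kernel of the surjection $\Pic^+(R)\to\Pic(R)$ is the cokernel of the sign map $R^\times/R^{\times2}\to\{\pm1\}^m$. The source and the target of this map both have order $2^m$, so it is surjective if and only if it is injective. The lemma follows.
\end{proof}

\begin{lemma}\label{L:even}
Let $f\in\Z[X]$ be monic and irreducible of degree $n$, with real roots, and let $K=\Q[X]/(f)$. If $|\PP(f,C)|$ is odd for some class $C$, then $h^+(K)$ is odd.
\end{lemma}

\begin{proof}
Suppose that $h^+(K)$ is even. For a pair $(L,x)$ with characteristic polynomial $f$, the space $L\otimes\Q$ is one-dimensional over $K$, and every element of $K$ acts on it as a self-adjoint operator. The order $\{a\in K:aL\subseteq L\}$ depends only on the isomorphism class of the pair. Fix an order $R$ of $K$. It is enough to find an involution without fixed points on the set of elements of $\PP(f,C)$ whose order is $R$.

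We first choose an invertible ideal $\fa$ of $R$ and a totally positive $\gamma\in K$ with $\fa^2=\gamma R$. If $R$ has a totally positive unit that is not a square in $R^\times$, let $\gamma$ be such a unit and let $\fa=R$. Otherwise Lemma~\ref{L:pic} shows that $|\Pic(R)|$ is even and that the units of $R$ have all patterns of signs. We then let $\fa$ have order $2$ in $\Pic(R)$, and let $\gamma$ be a totally positive generator of $\fa^2$. In both cases,
\begin{equation}\label{E:nontrivial}
\text{no $c\in K^\times$ satisfies both $\fa=cR$ and $\gamma=c^2$.}
\end{equation}

Given $(L,x)$ with order $R$, let $L^\dagger=\fa L$, with the same operator and with the form $(a,b)\mapsto\gamma^{-1}a\cdot b$. This form is positive definite because $\gamma$ is totally positive. For a prime $v$, let a subscript $v$ denote the tensor product with $\Z_v$, and choose a generator $c_v$ of $\fa_v$. Multiplication by $c_v$ is an isomorphism of $R_v$-modules $L_v\to L^\dagger_v$. It pulls the new form back to $(a,b)\mapsto u_va\cdot b$, where $u_v=c_v^2/\gamma\in R_v^\times$. Hence $L^\dagger$ is unimodular, its order is $R$, and $(L^\dagger,x)$ belongs to $C$.

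Multiplication by $\gamma$ is an isomorphism from $(L,x)$ to $(L^{\dagger\dagger},x)$, so we have an involution on isomorphism classes. An isomorphism from $(L,x)$ to $(L^\dagger,x)$ would be multiplication by some $c\in K^\times$ with $c^2=\gamma$ and $cL=\fa L$. Then $c^{-1}c_vL_v=L_v$, so $c^{-1}c_v\in R_v^\times$ for all $v$, and $\fa=cR$. This contradicts \eqref{E:nontrivial}.
\end{proof}

In the other direction, a field of degree $n-1$ with odd narrow class number gives a set $\PP(f,C)$ with just one element.

\begin{lemma}\label{L:seed}
Let $k=\Q(\theta)$ be totally real of degree $n-1$, with $\theta\in\OO_k$ and with $h^+(k)$ odd. Let $t\in\Z$, let $f$ be the product of $X-t$ and the minimal polynomial of $\theta$, and let $M$ be a positive multiple of $\disc(f)$. Then there is a class $C$ modulo $M$ for which $\PP(f,C)$ has exactly one element. This element has the form $(I\perp\Z,\theta\oplus t)$, where $I$ is a fractional ideal of $k$, and it has exactly four automorphisms.
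\end{lemma}

\begin{proof}
A positive definite form on $k$ for which $\theta$ is self-adjoint is given by $\Tr_{k/\Q}(\beta ab)$ with $\beta$ totally positive. A fractional ideal $I$ is unimodular for this form if and only if $\beta I^2\mathfrak d=\OO_k$, where $\mathfrak d$ is the different. Since $h^+(k)$ is odd, a solution $(I,\beta)$ exists, and the narrow class of $I$ is unique. For a given $I$, the element $\beta$ is unique up to a totally positive unit, which is a square by Lemma~\ref{L:pic}. So every solution has the form $(cI,c^{-2}\beta)$ with $c\in k^\times$, and all solutions give isomorphic lattices with operator.

Let $L_0=I\perp\Z$ and $x_0=\theta\oplus t$, and let $C$ be the class of $x_0$ modulo $M$. An endomorphism of $L_0$ commuting with $x_0$ is multiplication by an element of $\OO_k\times\Z$, and it is an isometry if and only if its square is $1$. So $(L_0,x_0)$ has four automorphisms.

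Now let $(L,x)$ represent any element of $\PP(f,C)$, and identify $\Q[X]/(f)$ with $k\times\Q$. Every element of $\OO_k\times\Z$ is the image of $h/M$ for some $h\in\Z[X]$. For such an $h$, the operator $h(x_0)$ is zero on $L_0/ML_0$, so $h(x)$ is zero on $L/ML$. Therefore $L$ is stable under $\OO_k\times\Z$. The two primitive idempotents of this ring are self-adjoint, so $L$ is the orthogonal sum of a unimodular lattice that is an $\OO_k$-module of rank one and a unimodular lattice of rank one. By the first paragraph, $(L,x)\cong(L_0,x_0)$.
\end{proof}

We will control the completions of our fields with the following explicit form of Krasner's lemma.

\begin{lemma}\label{L:krasner}
Let $f,f_1\in\Z[X]$ be monic of degree $n$, with $\Delta=\disc(f)\neq0$, and let $v$ be a prime. If $f_1\equiv f\pmod{v\Delta^2}$, then $\Q_v[X]/(f_1)\cong\Q_v[X]/(f)$.
\end{lemma}

\begin{proof}
Let $\alpha\in\overline\Q_v$ be a root of $f$. Then $|\Delta|_v\leq|f'(\alpha)|_v=|f_1'(\alpha)|_v$ and $|f_1(\alpha)|_v<|\Delta|_v^2$. By Hensel's lemma, $f_1$ has a root at distance less than $|\Delta|_v$ from $\alpha$. Distinct roots of $f$ are at distance at least $|\Delta|_v$ from each other. So the $n$ open discs of radius $|\Delta|_v$ about the roots of $f$ are disjoint, and each contains exactly one root of $f_1$. This gives a Galois equivariant bijection between the two sets of roots.
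\end{proof}

\section{Counting operators with a given reduction modulo $\ell$}\label{S:counting}

Fix an odd prime $\ell$. Let $W=\F_\ell^n$ with the standard dot product, let $G$ be its orthogonal group, and let $V$ be the space of self-adjoint operators on $W$. The group $G$ acts on $V$ by conjugation, preserving the nondegenerate form $\tr(zz')$. We write $G_z$ for the stabilizer of $z\in V$. Recall that a nondegenerate symmetric bilinear space over $\F_\ell$ is determined by its dimension and by its determinant modulo squares.

\begin{lemma}\label{L:orbits}
Let $U$ be a nondegenerate symmetric bilinear space of dimension $m\geq1$ over $\F_\ell$.
\begin{enumerate}[(a)]
\item Two self-adjoint operators on $U$ with the same irreducible characteristic polynomial are conjugate under $O(U)$, and the stabilizer of each is $\{\pm1\}$.
\item The nilpotent self-adjoint operators on $U$ form at most $3^m$ orbits under $O(U)$.
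\end{enumerate}
\end{lemma}

\begin{proof}
(a) If the characteristic polynomial is $g$, identify $U$ with the field $E=\F_\ell[X]/(g)$ so that the operator is multiplication by $X$. The form becomes $\Tr_{E/\F_\ell}(\beta ab)$ for some $\beta\in E^\times$, and by changing the identification we may multiply $\beta$ by any nonzero square. The determinant of $U$ determines the norm of $\beta$ modulo squares, and hence $\beta$ modulo squares. This proves the conjugacy. An endomorphism commuting with the operator is multiplication by an element of $E$, and it is an isometry only if that element is $\pm1$.

(b) Let $z$ be nilpotent and self-adjoint, and let $d\geq1$ be minimal with $z^d=0$. The symmetric form $a\cdot z^{d-1}b$ is nonzero and $\ell$ is odd, so $w\cdot z^{d-1}w\neq0$ for some $w\in U$. The subspace $\F_\ell[z]w$ is isomorphic to $\F_\ell[X]/(X^d)$, and the form on it sends $(a,b)$ to the coefficient of $X^{d-1}$ in $\beta ab$, for some unit $\beta$. There are two classes of units modulo squares, so there are at most two possibilities for this block. The block is nondegenerate and its orthogonal complement is stable under $z$. By induction, the orbit of $z$ is determined by a sequence of positive integers with sum $m$, each with one of two labels. There are $2\cdot3^{m-1}$ such sequences.
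\end{proof}

\begin{definition}
A {\em unit line} is a line in $W$ spanned by a vector $w$ with $w\cdot w=1$. Let $g\in\F_\ell[X]$ be monic and irreducible of degree $n-1$. Define $\Omega(g)$ to be the set of $z\in V$ of trace zero that preserve a unit line $e$ and have characteristic polynomial $g$ on $e^\perp$.
\end{definition}

Since $n-1\geq2$, the line $e$ is the only line preserved by such a $z$. The space $e^\perp$ has determinant $1$. So Lemma~\ref{L:orbits}(a) shows that any two elements of $\Omega(g)$ are conjugate under $G$, and that each has a stabilizer of order $4$.

\begin{definition}
A {\em marking} of a unimodular lattice $L$ of rank $n$ is an isometry $\iota:L/\ell L\to W$. Let $\XX$ be a set of representatives of the isomorphism classes of marked lattices $(L,\iota)$. Given a marking and $x\in\Sym(L)$, let $\bar x\in V$ be the operator that corresponds under $\iota$ to the reduction of $x$.
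\end{definition}

Every $L$ has a marking, and $\XX$ is finite. Since $\ell$ is odd, the map $x\mapsto\bar x$ identifies $\Sym(L)/\ell\Sym(L)$ with $V$. The $G$-orbit of $\bar x$ does not depend on the marking.

\begin{definition}
Let $f\in\Z[X]$ be monic of degree $n$ and let $C$ be a class modulo $M$. For $z\in V$, define $\nu_{f,C}(z)$ to be the number of triples $(L,\iota,x)$ such that $(L,\iota)\in\XX$, the pair $(L,x)$ represents an element of $\PP(f,C)$, and $\bar x=z$.
\end{definition}

The function $\nu_{f,C}$ is supported on the operators whose characteristic polynomial is $f$ modulo $\ell$.

\begin{lemma}\label{L:count}
We have
\[\nu_{f,C}(z)=\sum\frac{|G_z|}{|\Aut(L,x)|},\]
where the sum is over those $(L,x)\in\PP(f,C)$ for which $\bar x$ is in the $G$-orbit of $z$. In particular, if $f$ is irreducible modulo $\ell$ and $z$ has characteristic polynomial $f$ modulo $\ell$, then $\nu_{f,C}(z)=|\PP(f,C)|$.
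\end{lemma}

\begin{proof}
By Minkowski's lemma, an automorphism of finite order of $L$ that is trivial modulo $\ell$ is the identity. So a marked lattice has no nontrivial automorphisms, and $\nu_{f,C}(z)$ is the number of isomorphism classes of triples. For a given pair $(L,x)$, the number of markings with $\bar x=z$ is $|G_z|$ if there is at least one, and $\Aut(L,x)$ permutes these markings freely. This gives the formula. In the last assertion, Lemma~\ref{L:orbits}(a) shows that every element of $\PP(f,C)$ occurs in the sum and that $G_z=\{\pm1\}$. The group $\Aut(L,x)$ contains $-1$ and embeds in $G_z$, so each term is $1$.
\end{proof}

\section{Theta series and the Fourier transform in characteristic $2$}\label{S:theta}

Write $\ee(t)=\exp(2\pi it)$, and define $\psi(a)=\ee(a/\ell)$ for $a\in\F_\ell$. Division by $2$ in an argument of $\psi$ is always carried out in $\F_\ell$. Fix a prime $\lambda$ of $\Z[\zeta_\ell]$ above $2$, and let $\F$ be its residue field. The reduction of $\psi$ is a nontrivial character with values in $\F^\times$, which we also call $\psi$. We will view each $\nu_{f,C}$ as a function with values in $\F$.

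\begin{definition}
For functions $\phi,\phi':V\to\F$, put
\[\langle\phi,\phi'\rangle=\sum_{z\in V}\phi(z)\phi'(z),\qquad\hat\phi(z)=\sum_{u\in V}\phi(u)\psi(\tr(uz)).\]
\end{definition}

The pairing is nondegenerate, and $\langle\hat\phi,\phi'\rangle=\langle\phi,\widehat{\phi'}\rangle$.

We use two standard facts about congruences of modular forms. Part (a) of the next theorem follows from Sturm's bound \cite[Theorem 1]{Sturm}, since $\Gamma(N)$ has index at most $N^3$ in $\SL(2,\Z)$. Part (b) is a case of the $q$-expansion principle of Deligne and Rapoport \cite[VII, Corollaire 3.12]{DR}.

\begin{theorem}\label{T:qexp}
Let $F$ be a holomorphic modular form of positive integral weight $\rho$ on $\Gamma(N)$, with Fourier coefficients in $\Z[\zeta_N]$. Let $\mathfrak p$ be a prime of $\Z[\zeta_N]$ above $2$.
\begin{enumerate}[(a)]
\item If the coefficient of $\ee(t\tau)$ in $F$ lies in $\mathfrak p$ for all $t\leq\rho N^3/12$, then $F\equiv0\pmod{\mathfrak p}$.
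\item Suppose that $\gamma\in\SL(2,\Z)$ is congruent to the identity modulo the largest power of $2$ dividing $N$. If $F\equiv0\pmod{\mathfrak p}$, then $F|_\rho\gamma\equiv0\pmod{\mathfrak p}$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T:theta}
Let $M$ be prime to $\ell$, and let $\CC$ be a set of classes modulo $M$. For $\phi:V\to\F$ and $j\geq0$, put
\[a_j(\phi)=\sum_{C\in\CC}\ \sum_{s(f)=j}\langle\nu_{f,C},\phi\rangle.\]
There is a constant $\kappa_1$ with the following property. If $a_j(\phi)=0$ for all $j\leq(\ell M)^{\kappa_1}$, then $a_j(\hat\phi)=0$ for all $j$.
\end{theorem}

\begin{proof}
Let $\rho=n(n+1)/2$ and $N=128\ell M^2$, and choose $\kappa_1$ so that $\rho\ell N^3\leq(\ell M)^{\kappa_1}$ for all $\ell$ and $M$. Put $\mathfrak g=\sum_{u\in V}\psi(-\tr(u^2)/2)\in\Z[\zeta_\ell]$. Pairing $u$ with $-u$ shows that $\mathfrak g\equiv1\pmod 2$. Define
\[\phi^\sharp(z)=\mathfrak g^{-1}\sum_{u\in V}\psi(-\tr(u^2)/2)\,\phi(z-u).\]
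If $\phi_1(z)=\psi(\tr(z^2)/2)\phi(z)$, then $\phi_1^\sharp(z)=\mathfrak g^{-1}\psi(-\tr(z^2)/2)\hat\phi(z)$. Also, multiplying a function by $\psi(\pm\tr(z^2)/2)$ multiplies its $a_j$ by $\psi(\pm j/2)$. So it suffices to prove the theorem with $\phi^\sharp$ in place of $\hat\phi$. Lift $\phi$ to a function with values in $\Z[\zeta_\ell]$. The same formula then defines a lift of $\phi^\sharp$ with $\lambda$-integral values.

Fix $(L,\iota)\in\XX$ for the moment, and let $\Lambda=\Sym(L)$, which has rank $\rho$. Let $\Lambda^*$ be its dual for the form $\tr(xy)$. If $y\in\Lambda^*$ and $a\in\End(L)$ has adjoint $a'$, then $2\tr(ya)=\tr(y(a+a'))$ is an integer. Hence $\Lambda\subseteq\Lambda^*\subseteq\frac12\Lambda$. Give $\Lambda\otimes\Q$ the positive definite form $(x,y)=\tr(xy)/\ell$. For this form, the lattice $\ell M\Lambda$ has dual $M^{-1}\Lambda^*$.

Let $\Phi$ be a complex function on $\Lambda$ that is periodic modulo $\ell M\Lambda$. For $y\in M^{-1}\Lambda^*$, set
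\[\Phi^\vee(y)=\frac1{\covol(\ell M\Lambda)}\sum_{x\in\Lambda/\ell M\Lambda}\Phi(x)\,\ee((x,y)).\]
For $\tau$ in the upper half plane, put $\vartheta(\Phi,\tau)=\sum_x\Phi(x)\ee((x,x)\tau/2)$, and define $\vartheta(\Phi^\vee,\tau)$ in the same way. Poisson summation gives
\[\vartheta(\Phi,-1/\tau)=(\tau/i)^{\rho/2}\vartheta(\Phi^\vee,\tau).\]
Let $c$ be an integer, and suppose that $\Psi$ is a second such function, with
\begin{equation}\label{E:multiplier}
\Psi^\vee(y)=\ee(-c(y,y)/2)\,\Phi^\vee(y).
\end{equation}
Put $\sigma=-c-1/\tau$, so that $\vartheta(\Phi^\vee,\sigma)=\vartheta(\Psi^\vee,-1/\tau)$. Applying Poisson summation to each side, we get
\begin{equation}\label{E:transform}
\vartheta\Bigl(\Phi,\frac{\tau}{c\tau+1}\Bigr)=(\sigma/i)^{\rho/2}(\tau/i)^{\rho/2}\,\vartheta(\Psi,\tau).
\end{equation}
The factor on the right does not depend on $(L,\iota)$, and its square is $(c\tau+1)^\rho$.

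Choose $c$ with $c\equiv0\pmod{128M^2}$ and $c\equiv-1\pmod\ell$. For $x\in\Lambda$, let $w(x)=1$ if $(L,x)$ belongs to a class in $\CC$, and let $w(x)=0$ otherwise. We claim that \eqref{E:multiplier} holds for
\[\Phi(x)=w(x)\phi(\bar x),\qquad\Psi(x)=w(x)\phi^\sharp(\bar x).\]
Let $u$ run over representatives of $\Lambda/\ell\Lambda$ chosen inside $M\Lambda$. Since $w$ is periodic modulo $M\Lambda$, we have $\Psi(x)=\mathfrak g^{-1}\sum_u\psi(-\tr(\bar u^2)/2)\Phi(x-u)$. Let $y\in M^{-1}\Lambda^*$. Then $2My\in\Lambda$, so $y$ has a reduction $\bar y\in V$. Also $\tr(uy)$ is an integer, so $\ee((u,y))=\psi(\tr(\bar u\bar y))$. Completing the square, we find
\[\Psi^\vee(y)=\Phi^\vee(y)\,\mathfrak g^{-1}\sum_u\psi\bigl(\tr(\bar u\bar y)-\tr(\bar u^2)/2\bigr)=\Phi^\vee(y)\,\psi(\tr(\bar y^2)/2).\]
On the other hand, $-c\tr(y^2)/2$ is an integer whose residue modulo $\ell$ is $\tr(\bar y^2)/2$. This proves the claim.

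Now sum over $(L,\iota)\in\XX$, and put $\Theta=\sum\vartheta(\Phi,\tau)$ and $\Theta^\sharp=\sum\vartheta(\Psi,\tau)$. The coefficients of $\ee(j\tau/2\ell)$ in these two series reduce modulo $\lambda$ to $a_j(\phi)$ and $a_j(\phi^\sharp)$. By \eqref{E:transform},
\[\Theta^2\big|_\rho\begin{pmatrix}1&0\\c&1\end{pmatrix}=(\Theta^\sharp)^2.\]
Each lattice $2\ell M\Lambda$ is even. Its dual $(2M)^{-1}\Lambda^*$ contains $\Lambda$ and lies in $(4M)^{-1}\Lambda$, so its level divides $32\ell M^2$. Thus $\Theta^2$ is a linear combination of theta series of cosets, taken inside the dual lattice, of even lattices of rank $2\rho$ and level dividing $N/4$. Such theta series are holomorphic modular forms of weight $\rho$ on $\Gamma(N)$ \cite[Chapter 10]{Iwaniec}.

Let $\mathfrak p$ be a prime of $\Z[\zeta_N]$ above $\lambda$. By hypothesis, the coefficient of $\ee(t\tau)$ in $\Theta$ lies in $\mathfrak p$ for $t\leq\rho N^3/2$, and so the same holds for $\Theta^2$. By Theorem~\ref{T:qexp}(a), $\Theta^2\equiv0\pmod{\mathfrak p}$. By Theorem~\ref{T:qexp}(b), $(\Theta^\sharp)^2\equiv0\pmod{\mathfrak p}$. Power series over a field form an integral domain, so $\Theta^\sharp\equiv0\pmod{\mathfrak p}$. That is, $a_j(\phi^\sharp)=0$ for all $j$.
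\end{proof}

We next separate the polynomials that have the same value of $s(f)$. For the rest of this section, fix an \'etale $\Q$-algebra $A$ of degree $n$ and a finite set $S$ of primes with $\ell\notin S$.

\begin{definition}\label{D:M}
A class $C$ modulo $M$ is {\em admissible} if $M$ is prime to $\ell$, and if every monic $f\in\Z[X]$ of degree $n$ that reduces modulo $M$ to the characteristic polynomial of $C$ satisfies
\[\Q_v[X]/(f)\cong A\otimes\Q_v\quad\text{for all $v\in S$.}\]
For $T\geq1$, let $\MM(T)$ be the $\F$-span of the functions $\nu_{f,C}$ with $s(f)\leq T$ and with $C$ an admissible class modulo some $M\leq T$.
\end{definition}

\begin{corollary}\label{C:stable}
Let $J\in\MM(T)$.
\begin{enumerate}[(a)]
\item If $h:V\to\F$ depends only on the characteristic polynomial, then $hJ\in\MM(T)$.
\item We have $\hat J\in\MM((\ell T)^{\kappa_2})$, for a constant $\kappa_2$.
\end{enumerate}
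\end{corollary}

\begin{proof}
We may assume that $J=\nu_{f,C}$, where $s(f)\leq T$, the roots of $f$ are real, and $C$ is an admissible class modulo $M\leq T$. Part (a) holds because $h$ is constant on the support of $\nu_{f,C}$.

For (b), note that if $f_1$ is monic of degree $n$ with real roots and $s(f_1)\leq T$, then its coefficients have absolute value at most $2^nT^{n/2}$. Let $M'=2^aM$, where $2^{n+1}T^{n/2}<2^a\leq2^{n+2}T^{n/2}$. Then two such polynomials in $\Z[X]$ that are congruent modulo $M'$ are equal. Let $\CC$ be the set of classes modulo $M'$ that reduce to $C$ and have characteristic polynomial $f$ modulo $M'$. All these classes are admissible. For this $\CC$, and for every $\phi$, we have
\[a_{s(f)}(\phi)=\langle\nu_{f,C},\phi\rangle.\]

Put $T'=(\ell M')^{\kappa_1}$, which is at least $M'$ and at most $(\ell T)^{\kappa_2}$ for a suitable $\kappa_2$. Let $\phi$ be orthogonal to $\MM(T')$. Then $a_j(\phi)=0$ for all $j\leq T'$, so Theorem~\ref{T:theta} gives
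\[\langle\hat J,\phi\rangle=\langle\nu_{f,C},\hat\phi\rangle=a_{s(f)}(\hat\phi)=0.\]
Since the pairing is nondegenerate, $\hat J\in\MM(T')$.
\end{proof}

\section{Passing from reducible to irreducible operators}\label{S:finite}

This section takes place entirely over $\F_\ell$. Put $B=3^{n-1}$, and fix an element $b\in\F_{\ell^n}$ whose norm to $\F_\ell$ is $(-1)^{n(n-1)/2}$. We write $\Tr$ for the trace from $\F_{\ell^n}$ to $\F_\ell$.

\begin{definition}
An operator $z\in V$ is {\em primary} if its characteristic polynomial is a power of an irreducible polynomial. Let $D\subset V$ be the set of operators that are not primary. We write $\one_Z$ for the characteristic function of a subset $Z$ of $V$.

For a unit line $e$, let $V_e$ be the subspace of $V$ consisting of the operators that preserve $e$. Let $\tau_e\in G$ be the reflection that acts as $-1$ on $e$, and define $\pr_e:V\to V_e$ by $\pr_e(z)=(z+\tau_ez\tau_e)/2$.
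\end{definition}

Thus $\pr_e(z)$ is the block diagonal part of $z$ for the decomposition $W=e^\perp\oplus e$, and it has the same trace as $z$. The form $\tr(zz')$ is nondegenerate on $V_e$, and $\pr_e$ is the orthogonal projection.

\begin{lemma}\label{L:compress}
Let $\alpha$ generate $\F_{\ell^n}$ over $\F_\ell$, with minimal polynomial $f$. There is an operator $y\in V$ with characteristic polynomial $f$ that has the following property. For each monic $g\in\F_\ell[X]$ of degree $n-1$, the number of unit lines $e$ such that $\pr_e(y)$ has characteristic polynomial $g$ on $e^\perp$ is $1$ if $g(\alpha)/b$ is a square in $\F_{\ell^n}$, and is $0$ otherwise.
\end{lemma}

\begin{proof}
By Euler's formula, $\Tr(\alpha^i/f'(\alpha))$ is $0$ for $0\leq i<n-1$ and is $1$ for $i=n-1$. So the form $\Tr(ww'/f'(\alpha))$ on $\F_{\ell^n}$ has determinant $(-1)^{n(n-1)/2}$ in the basis $1,\alpha,\ldots,\alpha^{n-1}$, and the form $\Tr(bww'/f'(\alpha))$ has determinant $1$. Identify $W$ with $\F_{\ell^n}$ equipped with the latter form, and let $y$ be multiplication by $\alpha$.

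For $w\in W$ we have the identity of rational functions
\[w\cdot(X-y)^{-1}w=\Tr\left(\frac{bw^2}{f'(\alpha)(X-\alpha)}\right).\]
By partial fractions, this equals $g(X)/f(X)$ if and only if $bw^2=g(\alpha)$. In that case, comparing the leading terms at infinity shows that $w\cdot w=1$. On the other hand, if $w\cdot w=1$ and $e$ is the line through $w$, then Cramer's rule shows that $w\cdot(X-y)^{-1}w=g_e(X)/f(X)$, where $g_e$ is the characteristic polynomial of $\pr_e(y)$ on $e^\perp$. So the unit lines with $g_e=g$ correspond to the pairs $\pm w$ of solutions of $bw^2=g(\alpha)$. Since $g(\alpha)\neq0$, the lemma follows.
\end{proof}

\begin{lemma}\label{L:weil}
There is a constant $\ell_0(n)\geq3$ such that the following holds for $\ell\geq\ell_0(n)$. There are distinct monic irreducible polynomials $g_0,\ldots,g_B\in\F_\ell[X]$ of degree $n-1$, and generators $\alpha_0,\ldots,\alpha_B$ of $\F_{\ell^n}$ of trace zero, such that $g_j(\alpha_i)/b$ is a square if and only if $i=j$.
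\end{lemma}

\begin{proof}
For large $\ell$ there are at least $B+1$ monic irreducible polynomials of degree $n-1$. Choose any $B+1$ of them. They have no roots in $\F_{\ell^n}$, because $n-1$ does not divide $n$. Let $\chi$ be the complex quadratic character of $\F_{\ell^n}^\times$, and in this proof regard $\psi$ as complex valued. If $h$ is the product of a nonempty subset of the $g_j$, then $h$ is squarefree and nonconstant, so Weil's bound \cite[Chapter II]{Schmidt} gives
\[\Bigl|\sum_{\alpha\in\F_{\ell^n}}\chi(h(\alpha))\psi(a\Tr\alpha)\Bigr|\leq(\deg h)\,\ell^{n/2}\]
for every $a\in\F_\ell$. Averaging over $a$, we obtain the same bound for the sum of $\chi(h(\alpha))$ over the $\alpha$ of trace zero.

Let $\epsilon_0,\ldots,\epsilon_B$ be any signs. Expanding $\prod_j(1+\epsilon_j\chi(g_j(\alpha)))/2$, we see that the number of $\alpha$ of trace zero with $\chi(g_j(\alpha))=\epsilon_j$ for all $j$ is at least
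\[2^{-B-1}\ell^{n-1}-n(B+1)\ell^{n/2}.\]
At most $2\ell^{n/2}$ elements of $\F_{\ell^n}$ lie in proper subfields. Since $n\geq3$, every pattern of signs is therefore attained by a generator of trace zero, once $\ell$ is large in terms of $n$.
\end{proof}

\begin{theorem}\label{T:finite}
Let $\ell\geq\ell_0(n)$, and let $g_0,\ldots,g_B$ be as in Lemma~\ref{L:weil}. There is an $\F$-linear combination $J$ of the functions $\one_{\Omega(g_j)}$ such that the Fourier transform of $\one_D\hat J$ is nonzero at some operator with irreducible characteristic polynomial.
\end{theorem}

\begin{proof}
Let $J=\sum_jc_j\one_{\Omega(g_j)}$, where the $c_j\in\F$ will be chosen shortly. For a unit line $e$, let $J_e$ be the restriction of $J$ to $V_e$, and let
\[H_e(z)=\sum_{u\in V_e}J_e(u)\psi(\tr(uz))\qquad(z\in V_e)\]
be its Fourier transform on $V_e$. Since $J$ is $G$-invariant, $H_{\sigma e}(\sigma z\sigma^{-1})=H_e(z)$ for all $\sigma\in G$. Each operator in the support of $J$ lies in exactly one $V_e$. Hence
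\begin{equation}\label{E:Jhat}
\hat J(z)=\sum_eH_e(\pr_e(z))\qquad(z\in V),
\end{equation}
where the sum is over all unit lines.

We choose the $c_j$, not all zero, so that
\begin{equation}\label{E:primary}
H_e(z)=0\quad\text{for every $e$ and every primary $z\in V_e$.}
\end{equation}
To see that this is possible, note that a primary $z\in V_e$ has an eigenvalue $t\in\F_\ell$ on $e$. So $z=t+z_0$, where $z_0$ is zero on $e$ and nilpotent on $e^\perp$. Because $J_e$ is supported on operators of trace zero, $H_e(z)=H_e(z_0)$. The group $G$ is transitive on unit lines, so by Lemma~\ref{L:orbits}(b), condition \eqref{E:primary} amounts to at most $B$ homogeneous linear equations in the $B+1$ unknowns $c_j$.

Next we show that
\begin{equation}\label{E:cut}
\one_D(z)\hat J(z)=\sum_{e\,:\,z\in V_e}H_e(z)\qquad\text{for all $z\in V$.}
\end{equation}
If $z$ is primary, both sides are zero by \eqref{E:primary}. Suppose that $z\in D$. Let $\sigma$ act as $-1$ on one primary component of $W$ for $z$, and as $1$ on the others. Then $\sigma\neq\pm1$ and $\sigma^2=1$. Also $\sigma$ is a polynomial in $z$, so it is self-adjoint and therefore lies in $G$. In \eqref{E:Jhat}, the lines $e$ and $\sigma e$ give equal terms. Since $\F$ has characteristic $2$, the lines with $\sigma e\neq e$ contribute nothing.

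Consider a line with $\sigma e=e$ and $z\notin V_e$. If $\sigma$ were a scalar on $e^\perp$, then $e$ would be an eigenspace of $\sigma$, and so would be preserved by $z$. Hence $\sigma$ has two nonzero eigenspaces in $e^\perp$. An operator in the support of $J_e$ is irreducible on $e^\perp$, so it does not commute with $\sigma$. Thus conjugation by $\sigma$ is an involution without fixed points on the support of $J_e$. Moreover $\sigma$ commutes with $z$ and with $\tau_e$, and hence with $\pr_e(z)$. The terms in the sum defining $H_e(\pr_e(z))$ therefore cancel in pairs.

The remaining lines are those with $\sigma e=e$ and $z\in V_e$. The second condition implies the first, because $\sigma$ is a polynomial in $z$, and it also gives $\pr_e(z)=z$. This proves \eqref{E:cut}.

The number $|V_e|$ is odd, so it equals $1$ in $\F$. By \eqref{E:cut} and Fourier inversion on each $V_e$, the Fourier transform of $\one_D\hat J$ takes at $-y$ the value
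\[\sum_e\sum_{z\in V_e}H_e(z)\psi(-\tr(z\pr_e(y)))=\sum_eJ_e(\pr_e(y)).\]
Choose $i$ with $c_i\neq0$, and let $y$ be the operator that Lemma~\ref{L:compress} attaches to the element $\alpha_i$ of Lemma~\ref{L:weil}. Every $\pr_e(y)$ has trace zero. So $J_e(\pr_e(y))$ equals $c_j$ if $\pr_e(y)$ has characteristic polynomial $g_j$ on $e^\perp$, and it is zero if this polynomial is none of the $g_j$. By the two lemmas, $g_i$ occurs for exactly one line $e$, and no other $g_j$ occurs. The value above is therefore $c_i\neq0$. The characteristic polynomial of $-y$ is irreducible, so we are done.
\end{proof}

\section{Raising the degree}\label{S:step}

We now combine the previous sections to obtain the inductive step.

\begin{theorem}\label{T:step}
Let $n\geq3$, and let $k$ be a totally real field of degree $n-1$ with $h^+(k)$ odd. Let $S$ be a finite set of primes, with product $P$. Let $\ell\geq\ell_0(n)$ be a prime that is inert in $k$ and is not in $S$. Then there is a totally real field $K$ of degree $n$ such that
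\begin{enumerate}[(1)]
\item $h^+(K)$ is odd,
\item $K\otimes\Q_v\cong(k\times\Q)\otimes\Q_v$ for every $v\in S$,
\item $\ell$ is inert in $K$,
\item $d_K\leq(\ell Pd_k)^{\kappa}$, where $\kappa$ depends only on $n$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use Definition~\ref{D:M} with $A=k\times\Q$, and we put $Y=\ell Pd_k$.

Let $g\in\F_\ell[X]$ be monic and irreducible of degree $n-1$. We claim that
\begin{equation}\label{E:seed}
\one_{\Omega(g)}\in\MM(Y^{\kappa_3}).
\end{equation}
Since $\ell$ is inert in $k$, there is some $\theta\in\OO_k$ whose image in the field $\OO_k/\ell\OO_k$ is a root of $g$. Then $k=\Q(\theta)$, and the minimal polynomial of $\theta$ reduces to $g$. By Minkowski's second theorem, $\OO_k$ has a $\Z$-basis all of whose conjugates are $O_n(d_k^{1/2})$. So we may choose $\theta$ with all conjugates $O_n(\ell d_k^{1/2})$. Let $0\leq t<\ell$ satisfy $t\equiv-\Tr_{k/\Q}(\theta)\pmod\ell$. Let $f$ be the product of $X-t$ and the minimal polynomial of $\theta$, and let $M=P\disc(f)^2$. Both $s(f)$ and $M$ are at most $Y^{\kappa_3}$, for a suitable $\kappa_3$.

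Let $C$ be the class modulo $M$ given by Lemma~\ref{L:seed}. The polynomial $f$ is separable modulo $\ell$, so $M$ is prime to $\ell$, and $C$ is admissible by Lemma~\ref{L:krasner}. The unique element $(I\perp\Z,\theta\oplus t)$ of $\PP(f,C)$ has four automorphisms. Its reduction lies in $\Omega(g)$, which is a single $G$-orbit with stabilizers of order $4$. So Lemma~\ref{L:count} gives $\nu_{f,C}=\one_{\Omega(g)}$, and this proves \eqref{E:seed}.

It follows that the function $J$ of Theorem~\ref{T:finite} lies in $\MM(Y^{\kappa_3})$. Apply parts (b), (a) and (b) of Corollary~\ref{C:stable}, in that order. We find that the Fourier transform of $\one_D\hat J$ lies in $\MM(Y^{\kappa_4})$. By Theorem~\ref{T:finite}, it is nonzero at some $z\in V$ with irreducible characteristic polynomial. Hence there are a polynomial $f_1$ with $s(f_1)\leq Y^{\kappa_4}$ and an admissible class $C_1$ such that $\nu_{f_1,C_1}(z)$ is odd.

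In particular $\PP(f_1,C_1)$ is not empty. So $f_1$ has real roots, it reduces to the characteristic polynomial of $C_1$, and it is irreducible modulo $\ell$. Thus $K=\Q[X]/(f_1)$ is a totally real field satisfying (2) and (3). By Lemma~\ref{L:count}, $|\PP(f_1,C_1)|$ is odd, and (1) follows from Lemma~\ref{L:even}. Finally,
\[d_K\leq\disc(f_1)\leq(4s(f_1))^{n(n-1)/2},\]
which gives (4).
\end{proof}

\section{Fields with odd narrow class number}\label{S:main}

To keep the discriminants small, we need small inert primes. By a theorem of Lagarias, Montgomery and Odlyzko \cite[Theorem 1.1]{LMO}, there is an absolute constant $A_0$ such that, for every Galois number field $E\neq\Q$, each conjugacy class of its Galois group is the Frobenius class of a prime that is unramified in $E$ and is at most $2d_E^{A_0}$.

\begin{lemma}\label{L:inert}
Let $k$ be an $S_m$-field with $m\geq2$, and let $S$ be a finite set of primes, with product $P$. There is a prime $\ell\notin S$ that is inert in $k$ and satisfies
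\[\ell_0(m+1)\leq\ell\leq(Pd_k)^{\kappa},\]
where $\kappa$ depends only on $m$.
\end{lemma}

\begin{proof}
Let $P'$ be the product of the primes that are in $S$ or are less than $\ell_0(m+1)$. Let $E$ be the compositum of $\Q(\sqrt{P'})$ and the conjugates of $k$. The discriminant of a compositum of two fields divides a product of powers of their discriminants, with exponents bounded by their degrees. So $d_E$ is at most a power of $P'd_k$ whose exponent depends only on $m$. Apply the theorem above to an element of the Galois group of $E$ that permutes the embeddings of $k$ in an $m$-cycle. The resulting prime is inert in $k$. It is unramified in $E$, so it does not divide $P'$.
\end{proof}

\begin{theorem}\label{T:main}
Let $n\geq2$. There is a constant $\delta=\delta(n)>0$ with the following property. Let $S_0$ be a finite set of primes. For all sufficiently large $X$, there are at least $X^\delta$ pairwise nonisomorphic fields $K$ of degree $n$ with $d_K\leq X$ such that
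\begin{enumerate}[(1)]
\item $K$ is totally real, and its Galois closure has group $S_n$,
\item the narrow class number of $K$ is odd,
\item every prime of $S_0$ splits completely in $K$.
\end{enumerate}
In particular, these fields have odd class number, their units have all $2^n$ patterns of signs, and their totally positive units are squares.
\end{theorem}

\begin{proof}
Let $r$ be a prime with $r\equiv1\pmod{8\prod_{v\in S_0}v}$, and let $K_2=\Q(\sqrt r)$. Every prime of $S_0$ splits in $K_2$, and $h^+(K_2)$ is odd by genus theory. For each $m\geq2$ we will construct a totally real $S_m$-field $K_m$ and a prime $\ell_m$ such that
\begin{enumerate}[(a)]
\item $h^+(K_m)$ is odd,
\item $K_m\otimes\Q_v\cong(K_2\times\Q^{m-2})\otimes\Q_v$ for all $v\in S_0\cup\{r\}$,
\item $K_m\otimes\Q_{\ell_m}$ is a field,
\item $d_{K_m}$ and $\ell_m$ are at most $r^{b_m}$, where $b_m$ depends only on $m$.
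\end{enumerate}
For $m=2$ we take $\ell_2=r$.

Suppose that $K_m$ and $\ell_m$ have been constructed. Let $S=S_0\cup\{r,\ell_m\}$. The product of the primes in $S$ is at most $r^{2+b_m}$. Let $\ell_{m+1}$ be the prime that Lemma~\ref{L:inert} gives for $K_m$ and $S$. Let $K_{m+1}$ be the field that Theorem~\ref{T:step} gives for $K_m$, $S$ and $\ell_{m+1}$. Then (a) through (d) hold with $m+1$ in place of $m$.

It remains to determine the Galois group $H$ of the closure of $K_{m+1}$, which is a transitive subgroup of $S_{m+1}$. By (c) and Theorem~\ref{T:step}(2), a decomposition group at $\ell_m$ has one orbit of size $m$ and one fixed point. So $H$ is doubly transitive. By (b), a decomposition group at $r$ has one orbit of size $2$ and fixes all other points, so $H$ contains a transposition. By double transitivity it contains all transpositions, and $H=S_{m+1}$. This completes the construction.

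The field $K_n$ satisfies (1), (2) and (3). By (b), the prime $r$ ramifies in $K_n$, and by (d) we have $d_{K_n}\leq X$ whenever $r\leq X^{1/b_n}$. For large $X$, the number of primes $r\leq X^{1/b_n}$ in our progression is at least a positive constant, depending on $S_0$ and $n$, times $X^{1/b_n}/\log X$. A field of discriminant at most $X$ has at most $\log_2X$ ramified primes, so it arises from at most that many values of $r$. The theorem follows with $\delta=1/(2b_n)$. The last assertion is Lemma~\ref{L:pic}.
\end{proof}

\end{document}
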